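\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\,\mathrm{d}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\scal}[1]{\langle #1\rangle}

\title{Non-trivial scattering for $\Phi^4_2$ and $\Phi^4_3$\\ throughout the massive symmetric phase}
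\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $\Phi^4$ quantum field theories in two and three space-time dimensions have a non-trivial scattering matrix whenever their susceptibility is finite. The coupling is not required to be small. The proof compares two estimates on the truncated Euclidean four-point function near the two-particle threshold: a lower bound that comes from correlation inequalities, and an upper bound that would hold if incoming and outgoing states coincided.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\textbf{Background.}
One constructs a Euclidean field in order to obtain, by Osterwalder--Schrader reconstruction, a relativistic theory of interacting particles. The first test of interaction is that the Euclidean measure is not Gaussian. For the $\Phi^4$ models, stochastic quantisation has settled this at every coupling \cite{GH21,HS22}, and Chandra and Chevyrev \cite{CC25} found a short algebraic proof in the Da Prato--Debussche regime.

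As noted in \cite{CC25}, non-Gaussianity is necessary for interaction. It is not sufficient. If $\phi$ is a free field, then $\phi+{:}\phi^3{:}$ is non-Gaussian, yet it describes the same free particles as $\phi$. The property which separates a theory from such examples is that its scattering matrix $S$ differs from the identity. For $\Phi^4_2$ and $\Phi^4_3$ this was proved in the 1970s for small coupling, by showing that perturbation theory is asymptotic to $S$ \cite{OS76,EEF76,Con77}. That method gives no information at strong coupling.

\medskip\noindent\textbf{Our contribution.}
We remove the smallness condition. Our main result, Theorem~\ref{thm:main}, says the following.
\begin{quote}\itshape
Consider $\Phi^4_d$, $d\in\{2,3\}$, with any coupling $\lambda>0$ and any bare mass for which the susceptibility is finite. Then its lightest particle, of mass $m$, scatters: the two-particle $S$-matrix differs from the identity at energies arbitrarily close to $2m$.
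\end{quote}
The hypothesis holds whenever the $\varphi\mapsto-\varphi$ symmetric theory has a unique vacuum and a mass gap.

The argument avoids analytic continuation of scattering amplitudes. Place two fields at Euclidean time $-t$ and two at time $t$, with a spatial separation between $t^{1/4}$ and $4t$ within each pair. We show that the truncated four-point function, integrated over such configurations, has size at least $ce^{-4mt}$. If $S$ were the identity, locality and reflection positivity would make it smaller than $t^{-N}e^{-4mt}$ for every $N$.

To define $S$ one needs a mass shell which is isolated in the spectrum of the field. We know of no published proof of this at strong coupling, so we include one. It uses the generator of the Langevin dynamic for a noisy observation of the field.

\medskip\noindent\textbf{Related works.}
At weak coupling, the particle structure was established in \cite{GJS74,Bur77}. Beyond weak coupling, Glimm and Jaffe \cite{GJ74} showed that the two-point function of $\Phi^4_2$ has a particle pole for almost every bare mass in the single phase region, and Spencer \cite{Spe74} excluded even bound states. For the Ising model on a fixed lattice, Ornstein--Zernike theory covers the whole high temperature phase \cite{CIV03}. Ott and Velenik \cite{OV19} used it to exhibit the repulsion of two particles in the decay of even correlations. These lattice arguments use finite energy estimates which are not uniform in the lattice spacing.

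Several ideas below are borrowed. Combining a Gaussian convolution with the inequality of Ding, Song and Sun \cite{DSS23} is the method of Bauerschmidt and Dagallier \cite{BD24} for log-Sobolev inequalities. Reading off correlation asymptotics from a Schur complement in the Helffer--Sj\"ostrand formula \cite{HS94} goes back to Sj\"ostrand \cite{Sjo97}. Our lower bound is a variant of the second order skeleton inequality of Brydges, Fr\"ohlich and Sokal \cite{BFS83a}. We make it effective at strong coupling by diluting the interaction, in the spirit of Aizenman and Fern\'andez \cite{AF86}.

\medskip\noindent\textbf{Article structure.}
Section~\ref{sec:model} defines the model and lists the published results that we use. Section~\ref{sec:shell} isolates the mass shell, and Section~\ref{sec:lower} proves the lower bound on the four-point function. Section~\ref{sec:scatt} proves the upper bound and the main theorem. Appendix~\ref{app:div} contains a division lemma.

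\subsection{Notation}
We set $n=d-1$ and write $x=(x_0,\bx)\in\R\times\R^n$. For a function $G$ on space-time, $\hat G$ is its Fourier transform and $\tilde G(x_0)=\int G(x_0,\bx)\md\bx$. On the lattice $\eps\Z^d$, integrals are Riemann sums, and kernels are multiplied as integral operators. We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on the parameters $\lambda,r$ of the model but not on $\eps$ or $t$. A quantity is $O(t^{-\infty})$ if it is $O(t^{-N})$ for every $N$.

\section{The model and its lattice approximations}\label{sec:model}

Fix $d\in\{2,3\}$, $\lambda>0$ and $r\in\R$. Let $\eps$ be a negative power of $2$, let $\Lambda$ be an open box with integer corners, and let $V\ge0$ be a function. Consider the probability measure on fields $\varphi\colon\eps\Z^d\to\R$ vanishing outside $\Lambda$ with density proportional to
\begin{equation}\label{eq:model}
\exp\Big(-\int\Big[\tfrac12|\nabla_\eps\varphi|^2+\tfrac\lambda4\varphi^4+\tfrac12(r-c_\eps+V)\varphi^2\Big]\Big)\;,
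\end{equation}
where $c_\eps$ is the usual mass counterterm. For constant $V$, its moments converge as $\eps\downarrow0$ and then increase to a limit as $\Lambda\uparrow\R^d$. The limits are the Schwinger functions of a Wightman theory, except that the vacuum may fail to be unique. See \cite{GRS75,GJ87} for $d=2$ and \cite{Par77} for $d=3$. The theory obtained for $V=0$ is $\Phi^4_d$. We write $\sG$ for its two-point function and $\sU$ for \emph{minus} its truncated four-point function.

\begin{assumption}\label{ass:chi}
The susceptibility $\bar\chi=\int\sG(x)\md x$ is finite.
\end{assumption}

This assumption is in force for the rest of the article. For each $\lambda$ it holds on a half-line of values of $r$.

The corresponding lattice functions are denoted $G_V$ and $U_V$. We omit $V$ when it vanishes, and we take $\Lambda\uparrow\R^d$ at fixed $\eps$ unless a finite volume is specified. Set
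\begin{equation}\label{eq:T}
T^V_{xy}(u)=\mathrm{Cov}_V(\varphi_x\varphi_y,\varphi_u^2)=2G_V(x,u)G_V(u,y)-U_V(x,y,u,u)\;,
\end{equation}
so that $\partial_\sigma G_{\sigma V}(x,y)=-\frac12\int V\,T^{\sigma V}_{xy}$. For constant $V=s\ge 0$, define
\[
\chi(s,\kappa)=\int G_s(x)e^{\kappa x_0}\md x\in(0,\infty]\;,\qquad m_\eps=\sup\{\kappa:\chi(0,\kappa)<\infty\}\;.
\]
We use the following facts. The inequalities in (I1)--(I4) hold in boxes and on tori.
\begin{itemize}
\item[(I1)] (Griffiths, Lebowitz; see \cite{GJ87}.) Moments are non-negative, increase with $\Lambda$ and decrease with $V$. They are bounded by the Gaussian moments with the same covariance. In particular $U\ge0$ and $0\le T_{xy}(u)\le2G(x,u)G(u,y)$.
\item[(I2)] (Camia--Jiang--Newman \cite{CJN23}.) $U_V$ increases with $\Lambda$ and decreases with $V$.
\item[(I3)] (Aizenman--Graham \cite{AG83}.) For an absolute constant $c_0$,
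\[
U_V(x,y,u,v)\le c_0\lambda\int T^V_{xy}(z)\,G_V(z,u)\,G_V(z,v)\md z\;.
\]
\item[(I4)] (FKG and Ding--Song--Sun \cite{DSS23}; see \cite{BD24}.) For any real function $h$, the covariance $C_h$ of the measure \eqref{eq:model} tilted by $e^{\int h\varphi}$ satisfies $0\le C_h(x,y)\le G_V(x,y)$.
\item[(I5)] (Reflection positivity; see \cite[Sec.~5]{ADC21}.) If $\chi(0,0)<\infty$, then $\hat G(p)\lesssim|p|^{-2}$, $G$ decreases in each $|x_j|$, and $G(1,\mathbf 0)\lesssim\chi(0,0)$. Both $\tilde G$ and $G(\cdot,\mathbf 0)$ are Laplace transforms in $|x_0|$ of positive measures on $[m_\eps,\infty]$.
\item[(I6)] (Weak coupling \cite{BFS83b}, after rescaling.) For every $\kappa$ there is $s$ with $\limsup_{\eps\downarrow0}\chi(s,\kappa)<\infty$.
\end{itemize}

\begin{remark}
(I2) and (I3) are the images of Ising inequalities under the Simon--Griffiths approximation $\varphi_x=\gamma N^{-3/4}\sum_{i\le N}\sigma_{x,i}$, where $3\lambda\eps^d\gamma^4=1$ \cite{SG73}. The theorem of \cite{CJN23} states that $|u_4|$, the modulus of the fourth cumulant, increases in every coupling. Raising $V$ lowers the couplings inside a block, which gives (I2). The inequality of \cite{AG83} bounds $|u_4(1,2,3,4)|$ by a multiple of $\sum_{i,j}J_{ij}\,\mathrm{Cov}(\sigma_1\sigma_2,\sigma_i\sigma_j)\scal{\sigma_3\sigma_j}\scal{\sigma_4\sigma_j}$ plus products of three two-point functions. As $N\to\infty$ only the edges inside a block contribute. They have $J_{ij}\sim N^{-1}$, which gives (I3).
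\end{remark}

\begin{lemma}\label{lem:open}
For $0\le s\le s'$ one has
\begin{equation}\label{eq:lip}
\chi(s,\kappa)^{-1}\ge\chi(s',\kappa)^{-1}-(s'-s)\;.
\end{equation}
Furthermore, for each $A\ge1$ there is $\delta>0$ such that, for all small $\eps$, all $s\ge0$ and all $\kappa\in[0,A]$, the bound $\chi(s,\kappa)\le A$ implies $\chi(s,\kappa+\delta)\le2A$.
\end{lemma}

\begin{proof}
In a box, (I1) gives $-\partial_sG_s\le G_s^2$ pointwise. Comparison with the corresponding equation yields $G_s\le\sum_{k\ge0}(s'-s)^kG_{s'}^{k+1}$. Passing to infinite volume and integrating against $e^{\kappa x_0}$ proves \eqref{eq:lip}.

By (I6), there are $s_1$ and $A_1\ge4A$ such that $\chi(s',A+1)\le A_1$ for $s'\ge s_1$. Suppose that $s'\ge s$ and $\chi(s',\kappa+\delta')\le A_1$. Since $\chi(s',\kappa)\le A$, convexity in $\kappa$ gives $\chi(s',\kappa+\delta'')\le2A$ for $\delta''=\delta'A/A_1$. By \eqref{eq:lip}, we then have $\chi(s'',\kappa+\delta'')\le4A\le A_1$ for all $s''\ge s'-1/(4A)$. Starting from $s'=\max\{s,s_1\}$ and $\delta'=1$, we reach $s'=s$ in at most $4As_1+1$ steps. A last use of convexity concludes the proof.
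\end{proof}

The next lemma allows us to exchange the continuum and infinite volume limits.

\begin{lemma}\label{lem:limit}
As $\eps\downarrow0$, we have $\chi(0,0)\to\bar\chi$, and $G\to\sG$ and $U\to\sU$ as distributions.
\end{lemma}

\begin{proof}
Call $s\ge0$ good if $\limsup_\eps\chi(s,0)<\infty$. Let $s$ be good and take $V=s$. By Lemma~\ref{lem:open}, $\chi(s,\delta)$ is bounded in $\eps$ for some $\delta>0$.

Let $\Lambda'$ be the box obtained by doubling $\Lambda$ across one of its faces, and let $\theta$ be the reflection in that face. Given the field on the face, the two halves are independent mirror images, each distributed as the model in $\Lambda$ with an external field. Hence (I4) gives, for $f\ge0$ supported in $\Lambda$,
\[
\scal{\varphi(f)^2}_{\Lambda'}\le\scal{\varphi(f)^2}_\Lambda+\scal{\varphi(f)\varphi(\theta f)}_{\Lambda'}\;.
\]
The last term is exponentially small in the distance from the support of $f$ to the face, uniformly in $\eps$. Doubling repeatedly across all faces in turn, we see that the finite volume two-point function converges as $\Lambda\uparrow\R^d$, uniformly in $\eps$. By (I1) and (I2), the increase of the four-point function with $\Lambda$ lies between zero and the increase of the sum of its three pairings. So it converges uniformly as well, and the two limits commute.

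In particular $\chi(s,0)$ converges to the continuum susceptibility at $V=s$, which is at most $\bar\chi$. By \eqref{eq:lip}, $\max\{0,s-1/(2\bar\chi)\}$ is good too. Large $s$ are good by (I6), so $0$ is good.
\end{proof}

We record some consequences of these two lemmas and (I5). The masses $m_\eps$ are bounded away from $0$. They are also bounded above, because $\sG>0$. Since $\hat G(p)\lesssim(1+|p|^2)^{-1}$ and $d<4$,
\begin{equation}\label{eq:unif}
\int G^2\lesssim1\;,\qquad\tilde G(x_0)\lesssim e^{-m_\eps|x_0|}\;,\qquad G(x)\lesssim e^{-m_\eps|x_0|}\quad\text{for }|x_0|\ge1\;.
\end{equation}
By monotonicity, $G\to\sG$ locally uniformly away from the origin and $\tilde G\to\tilde\sG$ pointwise. The bound on $\hat G$ also shows that spatial averages of $\varphi$ against a test function are H\"older continuous in $x_0$ in mean square, uniformly in $\eps$. Together with (I1), this extends the convergence $U\to\sU$ to averages taken at sharp times.

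\section{The one-particle shell}\label{sec:shell}

We first show that raising the bare mass has a definite effect, at any coupling.

\begin{lemma}\label{lem:AG}
There is $c_1\in(0,1]$ such that, for small $\eps$ and all $s\ge0$,
\begin{equation}\label{eq:AG}
\int T^s_{xy}(u)\md u\ge2c_1\,(G_s*G_s)(x-y)\;.
\end{equation}
For every $w>0$ there is $\delta>0$ such that $w\chi(w,m_\eps+2\delta)\le2/c_1$ for all small $\eps$.
\end{lemma}

\begin{proof}
Insert (I3) into \eqref{eq:T} and integrate over $u$. This gives $(1+c_0\lambda\int G^2)\int T^s_{xy}\ge2G_s*G_s$, and \eqref{eq:AG} follows from \eqref{eq:unif}. Hence $-\partial_s\chi(s,\kappa)\ge c_1\chi(s,\kappa)^2$ for $0\le\kappa<m_\eps$, so that $\chi(w,\kappa)\le1/(c_1w)$. Let $\kappa\uparrow m_\eps$ and apply Lemma~\ref{lem:open}.
\end{proof}

Next we work on a discrete torus of side $N$ with an odd number of sites per side, identified with a cube centred at the origin. Let $G^N_s$ be its two-point function. If $\Lambda$ is the interior of the cube, then (I1) and the Simon--Lieb inequality \cite{Lie80} give
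\[
0\le G_s^N(x)-G_{s,\Lambda}(0,x)\le\eps^{d-2}\sum_{u\in\Lambda,\ v\notin\Lambda,\ u\sim v}G_s(u)\,G^N_s(x-v)\;.
\]
Summing over $x$, first without and then with the weight $e^{\kappa x_0}\le e^{\kappa N/2}$, we find that at fixed $\eps$
\begin{equation}\label{eq:torus}
\lim_{N\to\infty}\int|G^N_s-G_s|\,e^{\kappa x_0}=0\qquad\text{if $\kappa\ge0$ and $\chi(s,\kappa')<\infty$ for some $\kappa'>\kappa$.}
\end{equation}
In particular $\int G_s^N\le\chi_1:=\bar\chi+1$ for small $\eps$ and large $N$.

Let $C_h$ be the covariance on the torus with $V=w$ and external field $h$. The key observation is that it depends on $h$ in a Lipschitz way, with a constant that decays at the full exponential rate.

\begin{lemma}\label{lem:grad}
For all $h$ and $x$, we have $\|\nabla_hC_h(0,x)\|_{L^2}\le\sqrt{\chi_1}\,G^N_w(x)$.
\end{lemma}

\begin{proof}
Take two independent copies $\varphi,\varphi'$ at zero field and set $\varphi^\pm=(\varphi\pm\varphi')/\sqrt2$. Then
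\[
C_h(0,x)\,\scal{e^{\int h\varphi}}^2=\scal{\varphi^-_0\varphi^-_xe^{\sqrt2\int h\varphi^+}}\;.
\]
Given $\varphi^+$, the field $\varphi^-$ is a ferromagnet with even single-site measures, so the conditional expectation of $\varphi^-_0\varphi^-_x$ is positive. The right-hand side is therefore log-convex in $h$. The Hessian of $\log\scal{e^{\int h\varphi}}$ is $C_h$, which has norm at most $\chi_1$ by (I4). Hence $l(h)=\log C_h(0,x)$ has Hessian at least $-2\chi_1$. Using (I4) once more,
\[
\log G^N_w(x)\ge l\big(h+\nabla l(h)/(2\chi_1)\big)\ge l(h)+\|\nabla l(h)\|^2/(4\chi_1)\;.
\]
So $\|\nabla C_h\|^2\le4\chi_1C_h^2\log(G^N_w/C_h)$. We conclude with $a^2\log(1/a)\le1/4$ for $a\in(0,1]$.
\end{proof}

\begin{proposition}\label{prop:shell}
The masses $m_\eps$ converge to some $m>0$. There are $Z>0$, $M>m$ and a finite measure $\rho'$ on $[M^2,\infty)$ such that
\[
\hat\sG(p)=\frac Z{|p|^2+m^2}+\int\frac{\rho'(\mathrm da)}{|p|^2+a}\;.
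\]
\end{proposition}

\begin{proof}
Fix $w>0$ so small that $w\chi_1\le\frac1{10}$ and $\frac{10}9\sqrt{w\chi_1}\cdot\frac3{c_1}\le\frac1{10}$, and let $\delta$ be as in Lemma~\ref{lem:AG}. By \eqref{eq:torus}, for large $N$,
\begin{equation}\label{eq:wG}
w\int G^N_w(x)e^{\kappa x_0}\md x\le3/c_1\qquad\text{for }|\kappa|\le m_\eps+\delta\;.
\end{equation}

\emph{Step 1: the Helffer--Sj\"ostrand formula.}
Let $\varphi$ have the law with $V=0$ on the torus, let $\xi$ be an independent white noise, and set $y=\sqrt w\varphi+\xi$. The law of $y$ has density $e^{-\mathcal V}$ with
\[
\mathrm{Hess}\,\mathcal V(y)=1-wC\ge\tfrac9{10}\;,\qquad C:=C_{\sqrt wy}\;.
\]
Write $\E$ for expectation over $y$, and let $\cL=\nabla^*\nabla$ be minus the generator of its Langevin dynamic. By the Bakry--\'Emery gradient bound, $\cL$ has spectral gap at least $\frac9{10}$, and
\begin{equation}\label{eq:BE}
|\mathrm{Cov}(a,b)|\le\tfrac{10}9\,\|\nabla a\|_\infty\,\E\|\nabla b\|\;.
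\end{equation}
The Helffer--Sj\"ostrand formula \cite{HS94} states that the covariance $1+wG^N$ of $y$ is the compression of $(\cL+\mathrm{Hess}\,\mathcal V)^{-1}$ to constant vector fields. Let $\tau_x$ denote translation of $y$, a unitary operator on $L^2(e^{-\mathcal V})$ which commutes with $\cL$. In Fourier space the formula reads
\[
1+w\hat G^N(p,\mathbf0)=\scal{1,(\cL+1-K(p))^{-1}1}\;,\qquad K(p)=w\int C(0,x)e^{ipx_0}\tau_x\md x\;,
\]
for $p\in\frac{2\pi}N\Z$. Note that $K(p)$ makes sense for all complex $p$.

\emph{Step 2: the Schur complement.}
Let $R=(\cL+1)^{-1/2}$, so that $1+w\hat G^N=\scal{1,(1-RKR)^{-1}1}$. Split $K=\bar K+D$, where $\bar K$ is defined like $K$ with $\E C$ in place of $C$. Then $\bar K$ preserves the constants, on which it acts as
\[
k_N(p)=w\int\E C(0,x)e^{ipx_0}\md x\;.
\]
It also preserves their orthogonal complement, and its norm is at most $k_N(i\kappa)$ when $|\mathrm{Im}\,p|\le\kappa$.

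For unit vectors $f,f'$, the function $b=\overline{Rf}\cdot\tau_xRf'$ satisfies $\E\|\nabla b\|\le1$ by Cauchy--Schwarz. Thus \eqref{eq:BE}, Lemma~\ref{lem:grad} and \eqref{eq:wG} give
\[
\|RD(p)R\|\le\tfrac{10}9\sqrt{w\chi_1}\cdot\tfrac3{c_1}\le\tfrac1{10}\qquad\text{for }|\mathrm{Im}\,p|\le m_\eps+\delta\;.
\]
Suppose that $\kappa\le m_\eps+\delta$ and $k_N(i\kappa)\le\frac32$. For $|\mathrm{Im}\,p|\le\kappa$, the compression of $RKR$ to the complement of the constants has norm at most $\frac32\cdot\frac{10}{19}+\frac1{10}<\frac9{10}$. The Schur complement $F_N(p)$ of $1-RKR$ onto the constants is therefore analytic in this strip. Since $\scal{1,D1}=0$, it satisfies
\begin{equation}\label{eq:F}
|F_N(p)-1+k_N(p)|\le\tfrac1{10}\;.
\end{equation}
Moreover $F_N(p)=(1+w\hat G^N(p,\mathbf0))^{-1}$ for $p\in\frac{2\pi}N\Z$.

\emph{Step 3: passing to the limit.}
Along a subsequence of $N$, the convex functions $k_N(i\kappa)$ converge on $[0,m_\eps+\delta]$ to a function $k\le3/c_1$ with $k(0)\le\frac1{10}$. Let $\kappa<m_\eps+\delta$ satisfy $k(\kappa)<\frac32$. By Step~2, Montel's theorem and \eqref{eq:torus}, the function
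\[
F^\eps(p)=(1+w\hat G(p,\mathbf0))^{-1}
\]
extends analytically to $|\mathrm{Im}\,p|<\kappa$ with $|F^\eps|\le3$. For $\kappa'<\min\{\kappa,m_\eps\}$ we have $F^\eps(i\kappa')=(1+w\chi(0,\kappa'))^{-1}>0$, so \eqref{eq:F} gives $k(\kappa')\le\frac{11}{10}$. By continuity, $k\le\frac{11}{10}$ on all of $[0,m_\eps]$. By convexity, $k(m_\eps+\delta')<\frac32$ for $\delta'=c_1\delta/10$.

Thus $F^\eps$ is analytic and bounded by $3$ on $|\mathrm{Im}\,p|<m_\eps+\delta'$, where $\delta'$ does not depend on $\eps$. Furthermore $F^\eps(im_\eps)=0$, because $\chi(0,\kappa)\to\infty$ as $\kappa\uparrow m_\eps$ by Lemma~\ref{lem:open}.

Now let $\eps\downarrow0$ along a subsequence with $m_\eps\to m$. By Montel's theorem, $\hat\sG(p,\mathbf0)$ is meromorphic on $|\mathrm{Im}\,p|<m+\delta'$ with a pole at $im$. By \eqref{eq:unif}, it is analytic on $|\mathrm{Im}\,p|<m$. The K\"all\'en--Lehmann measure of $\sG$ is finite, since $\hat\sG\lesssim|p|^{-2}$. By Stieltjes inversion, the bottom of its support is an isolated atom at $m^2$. This also shows that $m$ does not depend on the subsequence.
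\end{proof}

In particular,
\begin{equation}\label{eq:OZ}
e^{-m|x_0|}\lesssim\tilde\sG(x_0)\lesssim e^{-m|x_0|}\;,\qquad\sG(x)\lesssim|x|^{-n/2}e^{-m|x|}\quad\text{for }|x|\ge1\;.
\end{equation}

\section{A lower bound on the four-point function}\label{sec:lower}

The following inequality contains a free function $\theta$. Taking $\theta$ small makes the first term dominate, however large $\lambda$ is. We abbreviate $x_j$ by $j$.

\begin{lemma}\label{lem:skeleton}
For every compactly supported function $0\le\theta\le2\lambda$,
\begin{align*}
U(1,2,3,4)&\ge\frac14\int\theta(u)\,T_{13}(u)\,T_{24}(u)\md u\\
&\quad-\iint\theta(u)\theta(v)\,G(u,v)^2\,G(2,u)G(v,4)\big[G(1,u)G(v,3)+G(1,v)G(u,3)\big]\md u\md v\;.
\end{align*}
\end{lemma}

\begin{proof}
It suffices to work in a box. The random walk representation \cite{BFS82,BFS83a} provides positive measures $\Q_{xy}$ of total mass $G(x,y)$ on functions $\ell\ge0$, the local times of walks from $x$ to $y$, such that
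\begin{equation}\label{eq:BFS}
\scal{\varphi_1\varphi_2\varphi_3\varphi_4}=\Q_{12}[G_{2\lambda\ell}(3,4)]+\Q_{13}[G_{2\lambda\ell}(2,4)]+\Q_{14}[G_{2\lambda\ell}(2,3)]\;.
\end{equation}
The splitting lemma of \cite{BFS83a} and (I1) give $\Q_{xy}[\ell_u]=\Q_{xu}[G_{2\lambda\ell}(u,y)]$ and
\begin{equation}\label{eq:second}
\Q_{xy}[\ell_u\ell_v]\le G(u,v)\big[G(x,u)G(v,y)+G(x,v)G(u,y)\big]\;.
\end{equation}
Applying \eqref{eq:BFS} to the points $x,y,u,u$ and using $G_{2\lambda\ell}(u,u)\le G(u,u)$, we obtain
\begin{equation}\label{eq:first}
\Q_{xy}[\ell_u]\ge\tfrac12T_{xy}(u)\;.
\end{equation}
Since $G_V$ decreases with $V$, \eqref{eq:BFS} also implies
\begin{equation}\label{eq:dilute}
U(1,2,3,4)\ge\Q_{13}\big[G(2,4)-G_{\theta\ell}(2,4)\big]\;.
\end{equation}
Let $V\ge0$ and $\sigma\in[0,1]$. By (I1) we have $0\le G-G_{\sigma V}\le\sigma GVG$, and by (I2) we have $U_{\sigma V}\le U$. Hence \eqref{eq:T} yields
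\[
T^{\sigma V}_{24}(u)\ge T_{24}(u)-2\sigma\big[(GVG)(2,u)\,G(u,4)+G(2,u)\,(GVG)(u,4)\big]\;.
\]
Integrating against $\frac12V(u)\md u\md\sigma$ gives
\[
G(2,4)-G_V(2,4)\ge\tfrac12\int V\,T_{24}-(GVGVG)(2,4)\;.
\]
Take $V=\theta\ell$ in \eqref{eq:dilute}, and apply \eqref{eq:first} and \eqref{eq:second}.
\end{proof}

For each large integer $t$, choose a smooth function $F=F_t\colon\R^n\times\R^n\to[0,1]$, with every derivative bounded uniformly in $t$, such that
\begin{itemize}
\item $F=1$ when $|\bx_1|,|\bx_2|\le t$ and $|\bx_1-\bx_2|\ge2t^{1/4}$;
\item $F=0$ unless $|\bx_1|,|\bx_2|\le2t$ and $|\bx_1-\bx_2|\ge t^{1/4}$.
\end{itemize}
From now on $x_1,x_2$ have time coordinate $-t$, and $x_3,x_4$ have time coordinate $t$. For a function $A$ of these four points, write
\[
[A]_t=\int F(\bx_1,\bx_2)\,F(\bx_3,\bx_4)\,A(x_1,x_2,x_3,x_4)\md\bx_1\cdots\mathrm d\bx_4\;.
\]

\begin{proposition}\label{prop:lower}
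There is $c>0$ such that $[\sU]_t\ge ce^{-4mt}$ for all large integers $t$.
\end{proposition}

\begin{proof}
We fix $t$ and take $\eps$ small depending on $t$. In particular we may replace $m_\eps$ by $m$ in the exponentials below. By translation invariance,
\[
\tau(u_0)=\iint T_{13}(u)\md\bx_1\md\bx_3
\]
depends only on $u_0$. By (I1), $\tau(u_0)\le2\tilde G(t+u_0)\tilde G(t-u_0)$. By \eqref{eq:AG} and \eqref{eq:OZ},
\[
\int\tau\ge2c_1(\tilde G*\tilde G)(2t)\gtrsim te^{-2mt}\;.
\]
Let $I=[-(1-\alpha)t,(1-\alpha)t]$. By \eqref{eq:unif}, the integral of $\tau$ outside $I$ is $O((\alpha t+1)e^{-2mt})$. We can therefore fix $\alpha>0$ such that $\int_I\tau\gtrsim te^{-2mt}$ for large $t$. Cauchy--Schwarz then gives $\int_I\tau^2\gtrsim te^{-4mt}$.

Let $\mathcal D=I\times[0,1)^n$ and $u\in\mathcal D$. By (I1),
\[
[T_{13}(u)T_{24}(u)]_t\ge\tau(u_0)^2-4\int\big(1-F(\bx_1,\bx_2)F(\bx_3,\bx_4)\big)\prod_{j=1}^4G(x_j-u)\md\bx_j\;.
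\]
As $\eps\downarrow0$, the last integral converges to the same expression with $\sG$, uniformly in $u\in\mathcal D$. By \eqref{eq:OZ}, the measure $\sG(x_j-u)\md\bx_j$, once normalised, has density $O(t^{-n/2})$ and gives mass $o(1)$ to $\{|\bx_j|>t\}$ as $t\to\infty$. So the integral is $o(1)e^{-4mt}$, and
\[
\int_{\mathcal D}[T_{13}(u)T_{24}(u)]_t\md u\gtrsim te^{-4mt}\;.
\]

Now apply Lemma~\ref{lem:skeleton} with $\theta=bt^{-1}\mathbf 1_{\mathcal D}$, where $b>0$ is a small constant. The first term contributes at least $c'be^{-4mt}$ to $[U]_t$, for some $c'>0$. In the second term we bound $F$ by $1$ and use \eqref{eq:unif}. Its contribution is at most a multiple of
\[
b^2t^{-2}e^{-4mt}\iint_{\mathcal D^2}G(u-v)^2e^{2m|u_0-v_0|}\md u\md v\lesssim b^2e^{-4mt}\;.
\]
Choose $b$ small enough and let $\eps\downarrow0$.
\end{proof}

\section{Non-triviality of the scattering matrix}\label{sec:scatt}

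\subsection{Scattering states}

Let $\phi$ be the Wightman field of $\Phi^4_d$, with Hilbert space $\cH$, vacuum $\Omega$ and energy--momentum $(H,\bP)$. By the FKG inequality, the two-point function controls the decay of all truncated correlations \cite{Sim73}. So the vacuum is unique and $H\ge m$ on its orthogonal complement. Let $\cH_1$ be the space of mass $m$ states generated by $\phi$ from $\Omega$, and set $\omega(\bp)=(m^2+|\bp|^2)^{1/2}$.

Choose $g$ such that $\hat g\in C_c^\infty(\R^d)$ equals $1$ near $(m,\mathbf0)$ and is supported in $\{p_0>0,\ p_0^2-|\bp|^2<M^2\}$. Set $B=\phi(g)$, with the convention that $B$ transfers energy--momentum in the support of $\hat g$. Let $B(x)$ be its space-time translates. By Proposition~\ref{prop:shell}, $b_\bx=B(0,\bx)\Omega$ belongs to $\cH_1$.

We use the following facts from Haag--Ruelle theory \cite{Rue62,Hep65}. First, commutators of fields smeared with Schwartz functions, applied to $\Omega$, are $O(|\bx|^{-\infty})$ in their relative displacement $x$ when $|x_0|\le|\bx|/2$. Their truncated vacuum expectations also decay rapidly under spatial separation. Second, there are isometries $\Omega^\pm$ from the symmetric Fock space over $\cH_1$ into $\cH$, which intertwine energy and momentum, such that
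\begin{equation}\label{eq:HR}
\Omega^\pm\int f(\bx_1,\bx_2)\,b_{\bx_1}\vee b_{\bx_2}=\lim_{s\to\pm\infty}e^{isH}\int(e^{-isH_0}f)(\bx_1,\bx_2)\,B(0,\bx_1)B(0,\bx_2)\Omega\;.
\end{equation}
Here $b\vee b'=(b\otimes b'+b'\otimes b)/\sqrt2$ and $H_0=\omega(\bp_1)+\omega(\bp_2)$, and $\hat f$ is smooth with compact support in $\{\bp_1\ne\bp_2\}$. The scattering matrix is $S=(\Omega^+)^*\Omega^-$.

For small $\delta>0$, let $\Pi$ be the spectral projection of $(H,\bP)$ onto
\[
\Sigma=\{H\le2m+\delta,\ H^2-|\bP|^2>4m^2\}\;.
\]
We compare the vectors
\[
\Phi(\bx)=\phi(0,\tfrac\bx2)\phi(0,-\tfrac\bx2)\Omega\;,\quad\Psi(\bx)=B(0,\tfrac\bx2)B(0,-\tfrac\bx2)\Omega\;,\quad\Psi^\pm(\bx)=\Omega^\pm\big(b_{\bx/2}\vee b_{-\bx/2}\big)\;.
\]
We write $\Phi_F=\int F(\bx_1,\bx_2)\phi(0,\bx_1)\phi(0,\bx_2)\Omega$, which is a superposition of translates of the $\Phi(\bx)$, and we define $\Psi_F$ and $\Psi_F^\pm$ in the same way. Since $F$ vanishes near the diagonal, $e^{-tH}\Phi_F$ is the Osterwalder--Schrader vector of two Euclidean fields at a common time. Its squared norm is $[\,\cdot\,]_t$ applied to the four-point Schwinger function.

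The first comparison uses only locality and the spectrum.

\begin{lemma}\label{lem:sharp}
If $\delta$ is small enough, then $\|\Pi(\Phi_F-\Psi_F)\|=O(t^{-\infty})$.
\end{lemma}

\begin{proof}
Let $\Theta$ be a smooth function of $(H,\bP)$ which equals $1$ on $\Sigma$ and is supported where $|H-2m|\le2\delta$ and $|\bP|=O(\sqrt\delta)$. Applying $\Theta$ amounts to smearing over translations. So
\[
W(x)=\Theta\,\phi(\tfrac x2)\phi(-\tfrac x2)\Omega\;,\qquad W_B(x)=\Theta\,B(\tfrac x2)B(-\tfrac x2)\Omega
\]
are vector-valued tempered distributions in $x\in\R^d$. Their Fourier variable is $k=(p_1-p_2)/2$, where $p_1$ and $p_2$ are the transfers of the left and right factors. The energy of $p_2$ is at least $m$, and that of $p_1+p_2$ is at most $2m+2\delta$. Hence both Fourier transforms are supported in $\{k_0\le\delta\}$. Those of the reflected distributions $W^r(x)=W(-x)$ and $W_B^r(x)=W_B(-x)$ are supported in $\{k_0\ge-\delta\}$.

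Take a smooth partition $1=\beta_-+\beta+\beta_+$ of the $k_0$-axis, with $\beta$ supported in $[-3\delta,3\delta]$ and $\beta_\pm$ in $\{\pm k_0\ge2\delta\}$. View these functions as Fourier multipliers. On the support of $\beta$, the energy of $p_2$ is at most $m+4\delta$, so both $p_1$ and $p_2$ are within $O(\sqrt\delta)$ of $(m,\mathbf0)$. There $\hat g=1$, so $\beta W=\beta W_B$. It follows that
\[
W-W_B=\beta_-(W-W^r)-\beta_-(W_B-W_B^r)\;.
\]
The multiplier $\beta_-$ is convolution in $x_0$ with a distribution which agrees with a Schwartz function outside any neighbourhood of $0$. By locality, $W-W^r$ vanishes for $|x_0|<|\bx|$. In the region $|x_0|\le|\bx|/2$, the smooth function $W_B-W^r_B$ and its derivatives are $O(|\bx|^{-\infty})$.

Now evaluate at $x_0=0$ and test in $\bx$ against $F(\mathbf X+\frac\bx2,\mathbf X-\frac\bx2)$. This function is supported in $t^{1/4}\le|\bx|\le4t$ and has bounded derivatives. Since $W$ and $W_B$ are tempered, the result is $O(t^{-\infty})$, uniformly in $\mathbf X$. Translating by $\mathbf X$ and integrating over $|\mathbf X|\le2t$ proves the claim.
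\end{proof}

The second comparison is where the absence of scattering enters.

\begin{lemma}\label{lem:transparent}
Suppose that $\Omega^+=\Omega^-$ on two-particle states of energy at most $2m+\delta$. Then $\|\Pi(\Psi(\bx)-\Psi^+(\bx))\|=O(|\bx|^{-\infty})$.
\end{lemma}

\begin{proof}
Let $B'=\phi(g')$, where $\hat g'(p)=(p_0-\omega(\bp))\hat g(p)$. Then $B'\Omega=0$, so
\[
v(\bx)=B'(0,\tfrac\bx2)B(0,-\tfrac\bx2)\Omega=\big[B'(0,\tfrac\bx2),B(0,-\tfrac\bx2)\big]\Omega
\]
decays rapidly. Its Fourier transform $\hat v(\bk)$, where $\bk=(\bp_1-\bp_2)/2$, is therefore smooth. It also has compact support. Commuting $H$ through the two factors of $\Psi$ gives
\[
\big(H-E(\bP,\bk)\big)\hat\Psi(\bk)=\hat v(\bk)\;,\qquad E(\bP,\bk)=\omega(\tfrac\bP2+\bk)+\omega(\tfrac\bP2-\bk)\;.
\]
Differentiating \eqref{eq:HR} in $s$, we obtain for $f\in C_c^\infty(\R^n\setminus\{0\})$
\begin{equation}\label{eq:cook}
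\int f\,(\hat\Psi^\pm-\hat\Psi)\md\bk=i\int_0^{\pm\infty}\!\!\int f(\bk)\,e^{is(H-E(\bP,\bk))}\,\hat v(\bk)\md\bk\md s\;.
\end{equation}
The inner integral decays rapidly in $s$, because $\nabla_\bk E\neq0$ for $\bk\ne0$.

Realise $\cH$ as a space $L^2(\nu)$ on which $H$ and $\bP$ act by multiplication. By Sobolev embedding, $\hat v$ is represented by a family $v_z(\bk)$ of smooth functions, supported in a fixed ball, with $\int\|v_z\|_{C^N}^2\,\nu(\mathrm dz)<\infty$ for every $N$.

By hypothesis, $\Pi\Psi^+=\Pi\Psi^-$. Subtract the two identities \eqref{eq:cook} and let $f$ run over a countable dense set. For almost every $z$ with $(H,\bP)(z)\in\Sigma$, we find that $v_z$ vanishes on $\{\bk:E(\bP,\bk)=H\}$. A direct computation shows that
\[
H-E(\bP,\bk)=\frac{4H^2}{(H+E)\big(H^2-(\omega_1-\omega_2)^2\big)}\Big(\frac{H^2-|\bP|^2-4m^2}4-|\bk|^2+\frac{(\bP\cdot\bk)^2}{H^2}\Big)\;,
\]
where $\omega_{1,2}=\omega(\frac\bP2\pm\bk)$. On bounded sets of $\bk$, the first factor and its inverse are smooth, uniformly on $\Sigma$. After a uniformly invertible linear change of $\bk$, the second factor is $\varrho^2-|\bk|^2$ with $\varrho>0$. So Lemma~\ref{lem:div} shows that $q_z=v_z/(H-E)$ is smooth, with $\|q_z\|_{C^N}\le C_N\|v_z\|_{C^{2N+2}}$. Setting $q_z=0$ for the remaining $z$, we obtain a smooth, compactly supported function $q\colon\R^n\to\cH$.

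By \eqref{eq:cook}, $\Pi(\hat\Psi-\hat\Psi^+)=q$ away from $\bk=0$. Hence $\Pi(\Psi-\Psi^+)$ is the sum of a rapidly decaying function and a polynomial in $\bx$. As $|\bx|\to\infty$, the vector $\Psi(\bx)$ tends weakly to zero by clustering, and so does $\Psi^+(\bx)$ by the Riemann--Lebesgue lemma. The polynomial therefore vanishes.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$ and $\lambda>0$, and suppose that Assumption~\ref{ass:chi} holds. Then, for every $\delta>0$, there is a two-particle state $\psi$ of energy at most $2m+\delta$ such that $\scal{\psi,S\psi}\ne\|\psi\|^2$. In particular $S\ne1$.
\end{theorem}

\begin{proof}
Suppose that the claim fails for some $\delta$, which we may take small. Since $\Omega^\pm$ are isometries, $\scal{\psi,S\psi}=\|\psi\|^2$ implies $\Omega^+\psi=\Omega^-\psi$. So Lemmas~\ref{lem:sharp} and~\ref{lem:transparent} apply, and they give
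\begin{equation}\label{eq:close}
\|e^{-tH}\Pi(\Phi_F-\Psi^+_F)\|=e^{-2mt}\,O(t^{-\infty})\;.
\end{equation}

Write $\sG_{ij}=\sG(x_i-x_j)$. By Proposition~\ref{prop:shell}, $[\sG_{13}\sG_{24}+\sG_{14}\sG_{23}]_t$ is the integral of $e^{-2tE}$ against a positive measure whose total mass is polynomially bounded in $t$. Here $E$ is the sum of the energies of two K\"all\'en--Lehmann modes. When $E\le2m+\delta$, both modes lie on the mass shell, in the region where $\hat g=1$. This part of the integral is thus exactly $\|e^{-tH}\Pi\Psi_F^+\|^2$, and the remainder is $e^{-4mt}O(t^{-\infty})$. Combining this with \eqref{eq:close}, we obtain
\[
\|e^{-tH}\Pi\Phi_F\|^2=[\sG_{13}\sG_{24}+\sG_{14}\sG_{23}]_t+e^{-4mt}\,O(t^{-\infty})\;.
\]
On the other hand, discarding all states except the vacuum and the range of $\Pi$,
\[
[\sG_{12}\sG_{34}+\sG_{13}\sG_{24}+\sG_{14}\sG_{23}-\sU]_t=\|e^{-tH}\Phi_F\|^2\ge[\sG_{12}\sG_{34}]_t+\|e^{-tH}\Pi\Phi_F\|^2\;.
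\]
Hence $[\sU]_t\le e^{-4mt}O(t^{-\infty})$, which contradicts Proposition~\ref{prop:lower}.
\end{proof}

\begin{remark}
The last step only needs a lower bound on a norm. This is why we require neither asymptotic completeness nor any information on bound states or singular spectrum at the threshold.
\end{remark}

\begin{remark}
The theorem does not determine $S$. In particular, for $d=2$ it does not exclude the constant two-particle value $S=-1$ of the Ising field theory. The proof uses (I1)--(I4) throughout, so it covers neither the phase with broken symmetry nor polynomials of higher degree.
\end{remark}

\appendix

\section{Division near the threshold}\label{app:div}

The point of the following estimate is that it remains uniform as the sphere shrinks.

\begin{lemma}\label{lem:div}
Let $n\in\{1,2\}$ and $0<\varrho\le R$. Let $v\in C^\infty(\R^n)$ be supported in $\{|\bk|\le R\}$ and vanish on $\{|\bk|=\varrho\}$. Then $q=v/(|\bk|^2-\varrho^2)$ is smooth and $\|q\|_{C^N}\le C\|v\|_{C^{2N+2}}$, where $C$ depends only on $N$ and $R$.
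\end{lemma}

\begin{proof}
The function $q$ is smooth because the denominator has non-zero gradient on its zero set. For a unit vector $e$, the value $q(se)$ is the second divided difference of $s'\mapsto v(s'e)$ at the nodes $-\varrho,\varrho,s$. It is thus an integral of the second derivative over a simplex, which gives $\sup|\partial_s^jq|\le\sup|\partial_s^{j+2}v|$. This settles the case $n=1$.

For $n=2$, the angular derivative $\partial_\vartheta$ commutes with the division. Hence
\[
|\partial_s^j\partial_\vartheta^lq|\le C\|v\|_{C^{j+l+2}}\;.
\]
In particular, the Taylor polynomial $q_N$ of $q$ at the origin, of degree $N-1$, has coefficients bounded by $C\|v\|_{C^{N+2}}$. Taylor's formula along rays then gives, for $j+l\le N$ and $0<s\le R$,
\[
|\partial_s^j\partial_\vartheta^l(q-q_N)|\le Cs^{N-j}\|v\|_{C^{2N+2}}\;.
\]
A Cartesian derivative of order $i\le N$ is a combination, with bounded coefficients, of the operators $s^{j-i}\partial_s^j\partial_\vartheta^l$ with $j+l\le i$. The claim follows.
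\end{proof}

\end{document}
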